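# Convexity, finite-dimensional attainment and optimality of slabs in the symmetric Gaussian isoperimetric problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study origin-symmetric sets of Gaussian measure $v$ and least Gaussian perimeter. For every $v\neq\frac12$ we prove that the infimum over all dimensions is attained in finite dimension, a conjecture stated by Heilman. More precisely, if $v>\frac12$ and $n\ge \frac4\pi(v-\frac12)^{-2}$, every minimizer in $\mathbb R^n$ is a cylinder over a smooth convex body of dimension less than $\frac4\pi(v-\frac12)^{-2}$. We then prove the symmetric Gaussian isoperimetric conjecture, with its equality cases, in every dimension for all $v\notin(\frac14,\frac34)$.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, and let
$$P(E)=(2\pi)^{-n/2}\int_{\partial^*E}e^{-|x|^2/2}\,d\mathcal H^{n-1}$$
be the Gaussian perimeter. Sets are identified up to null sets. Put
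$$I_n(v)=\min\{P(E):E\subset\mathbb R^n,\ E=-E,\ \gamma(E)=v\},\qquad I_\infty(v)=\inf_n I_n(v).$$
Then $I_n$ is nonincreasing in $n$, and $I_n(v)=I_n(1-v)$.

The problem of finding the minimizers goes back to Barthe [1]. The *symmetric Gaussian isoperimetric conjecture* [8, Conjecture 1.3] says that they are round cylinders $B^k_r\times\mathbb R^{n-k}$ or their complements.

### Previous results

- The case $n=1$ is elementary. Milman [14] recently proved the conjecture for $n=2$. He used the structure theory of Barchiesi, Cagnetti and Julin [3] for sets symmetric in each coordinate.
- For $n\ge3$, the conjecture was known only for $v$ sufficiently close to $0$ or $1$, by Barchiesi and Julin [4].
- La Manna [10] proved that centered balls are local minimizers for $r<\sqrt{n+1}$ and unstable for larger $r$. Heilman [8] classified convex minimizers under additional curvature assumptions.
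- Heilman [9] proved that *if* $E\times\mathbb R$ is a minimizer, then $E$ or its complement is convex. He noted that this hypothesis might fail in every dimension, and stated the conjecture that $I_\infty(v)$ is attained in finite dimension whenever $v\ne\frac12$. See also [3, Appendix B].

### New results

**Theorem 1 (attainment and convexity).** *Let $\frac12<v<1$ and $d(v)=\lfloor\frac4\pi(v-\frac12)^{-2}\rfloor$. Then $I_n(v)=I_\infty(v)$ for all $n\ge d(v)$.*

*Every symmetric set $E\subset\mathbb R^n$ with $\gamma(E)=v$ and $P(E)=I_\infty(v)$ is, after a rotation, of the form $K\times\mathbb R^{n-k}$. Here $k<d(v)$, and $K\subset\mathbb R^k$ is a bounded symmetric convex set with smooth boundary. In particular, this describes every minimizer when $n\ge d(v)$.*

**Theorem 2 (the conjecture for half of all volumes).** *Let $n\ge1$. For $\frac34\le v<1$, the minimizers are exactly the slabs $\{|x\cdot e|<t\}$ of measure $v$. For $0<v\le\frac14$, they are exactly the complements of slabs.*

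The threshold $0.75$ cannot be lowered to $0.70$ when $n\ge2$: at $v=0.7$ the disk has perimeter $0.4655\ldots$ and the slab has perimeter $0.4663\ldots$. Since coordinate slabs are symmetric in each coordinate, Theorem 2 also solves the problem of [3] in this range.

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Put $G(v)=\sqrt2\,\varphi(\Phi^{-1}(v))$. This is the limit, as $n\to\infty$, of the perimeter of the centered ball of measure $v$.

**Theorem 3 (the remaining volumes).** *For $\frac14\le v\le\frac34$,*
$$G(v)-0.038\le I_\infty(v)\le G(v).$$
*In particular, $0.526\le I_\infty(\frac12)\le\pi^{-1/2}=0.564\ldots$.*

We do not prove the full conjecture. For $n\ge3$ and $\frac14<v<\frac34$ it remains open. When $v\neq\frac12$ and $n$ is large, Theorem 1 reduces it to a question about smooth convex bodies of bounded dimension.

The analogous problem on the sphere is treated by Viana [17]. A limit of spheres, as discussed in [3, Appendix B], would bear on the value $I_\infty(v)$, but would not by itself identify the sets attaining it. We do not use the theorem of [17], because we could not verify one step in its arXiv version (the case $\beta_0=0$ of the balancing lemma in its Section 4).

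### The main idea

For large $N$, the norm of a Gaussian vector in $\mathbb R^N$ is an even function that is nearly Gaussian with variance $\frac12$. We add to $\mathbb R^n$ a variable $z$ with exactly this limiting law, on which the symmetry acts trivially.

Suppose a minimizer in the enlarged space depends on $z$. We replace $z$ by a true radial variable, which is slightly skewed. An exact integral identity shows that this lowers the perimeter by an amount independent of $n$. That is impossible for large $n$.

So minimizers do not depend on $z$, and stability in the $z$-direction makes them convex. A sharp second-variation estimate then bounds their dimension, and a comparison along dilations bounds their volume.

## 2. The auxiliary problem

Let $n\ge4$. Write $p=(x,z)\in\mathbb R^n\times\mathbb R$, and give this space the probability measure $\sigma$ with density proportional to $e^{-U}$, where
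$$U(x,z)=\tfrac12|x|^2+z^2.$$
Call a set or function *even* if it is invariant under $(x,z)\mapsto(-x,z)$. Let $J_n(v)$ be the least $\sigma$-weighted perimeter of an even set of measure $v$.

By $BV$ compactness, minimizers exist and $J_n$ is lower semicontinuous. The Gaussian isoperimetric inequality and the competitors $E_0\times\mathbb R$ and $\{z<t\}$ give
$$\varphi(\Phi^{-1}(v))\le J_n(v)\le\min\{I_n(v),\pi^{-1/2}\}.\tag{1}$$

Fix a minimizer $E$, with perimeter $P=J_n(v)$. Let $\Sigma$ be the regular part of its boundary, with the axis $\{x=0\}$ removed. We use the following notation.

- $\nu=(\nu_x,\nu_z)$ is the outer unit normal, $A=\nabla\nu$, and $H=\operatorname{tr}A$.
- $\mathbb E$ is the average over $\Sigma$ with respect to weighted area.
- $D$ is the ambient derivative and $\nabla$ the tangential one.
- $\mathcal L=\Delta_\Sigma-DU\cdot\nabla$, and $\operatorname{div}_UY=\operatorname{div}Y-DU\cdot Y$.

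### Standard facts

Off the axis, a local variation can be copied at the mirror point. So the usual regularity theory applies there [12; 15, §3.10]: $\Sigma$ is smooth, and the singular set has dimension at most $n-7$. There is a constant $\ell$ such that
$$H-DU\cdot\nu=-\ell\quad\text{on }\Sigma.\tag{2}$$

Consider a variation with even normal speed $f\in C_c^\infty(\Sigma)$. The first derivative of the measure is $P\,\mathbb Ef$. The second derivative of perimeter plus $\ell$ times measure is $P\,Q(f)$, where
$$Q(f)=\mathbb E\big[|\nabla f|^2-(|A|^2+1+\nu_z^2)f^2\big].$$
Minimality gives
$$Q(f)\ge0\quad\text{for even }f\text{ with }\mathbb Ef=0.\tag{3}$$

Locally uniformly, $\mathcal H^n(\Sigma\cap B_r(p))\le Cr^n$, including near the axis. To see this, remove the ball and its mirror image from $E$, and restore the measure elsewhere.

Since $n\ge4$, the singular set and the axis are both $\mathcal H^{n-2}$-null. Cover their compact parts by balls with $\sum r_i^{n-2}$ small, as in [16], and use a radial cutoff at infinity. This gives even functions $\zeta_j\in C_c^\infty(\Sigma)$ with
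$$0\le\zeta_j\le1,\qquad\zeta_j\to1\ \text{a.e.},\qquad \mathbb E\,(1+|p|^2)|\nabla\zeta_j|^2\to0.\tag{4}$$

**Lemma 4.**

(a) *$\mathbb E|p|^2<\infty$ and $\mathbb E|A|^2<\infty$.*

(b) *Inequality (3) holds for bounded, locally Lipschitz $f$ with $\nabla f\in L^2$.*

(c) *Let $Y$ be a smooth vector field with $|Y|+|DY|\le C(1+|p|^2)$ and $\mathbb E|\operatorname{div}_UY|<\infty$. Then*
$$\mathbb E\big[\operatorname{div}_UY-\nu\cdot DY\,\nu+\ell\,Y\cdot\nu\big]=0,\qquad P\,\mathbb E[Y\cdot\nu]=\int_E\operatorname{div}_UY\,d\sigma.\tag{5}$$

*Proof.* By (2) and the tangential divergence theorem,
$$\mathbb E\,\zeta_j\big[\operatorname{div}_UY-\nu\cdot DY\,\nu+\ell\,Y\cdot\nu\big]=-\mathbb E[Y\cdot\nabla\zeta_j].$$
For $Y=p$ this gives $\mathbb E\zeta_j(|p|^2-|\ell||p|)\le n+o(1)$. Hence $\mathbb E|p|^2<\infty$. For $Y$ as in (c), we can now pass to the limit using (4). The second identity in (5) is the divergence theorem on $E$.

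Fix an even $\chi\in C_c^\infty(\Sigma)$ with $\mathbb E\chi=1$, and apply (3) to $\zeta_j-(\mathbb E\zeta_j)\chi$. Fatou's lemma gives $\mathbb E|A|^2<\infty$. For (b), apply (3) to $\zeta_jf-\mathbb E[\zeta_jf]\chi$ and let $j\to\infty$. ∎

**Lemma 5.** *The function $J_n$ is concave and has a supporting line of slope $-\ell$ at $v$. If $v>\frac12$, then*
$$\sqrt\pi\,(v-\tfrac12)\le\ell\le\frac1{\sqrt\pi\,(1-v)}.\tag{6}$$

*Proof.* We use the argument of Bavard and Pansu [5]. The variation with speed $\zeta_j$ gives a smooth function $\psi\ge J_n$ near $v$ with
$$\psi(v)=P,\qquad\psi'(v)=-\ell,\qquad\psi''(v)=\frac{Q(\zeta_j)}{P(\mathbb E\zeta_j)^2}\le-\sqrt\pi+o(1).$$
The last inequality uses (1) and (4).

Let $0\le c<\sqrt\pi$. The lower semicontinuous function $J_n(v)+\frac c2(v-\frac12)^2$ has, at every point, an upper support function with negative second derivative. After subtracting any affine function, it therefore has no interior local minimum. So it is concave, with supporting slope $-\ell+c(v-\frac12)$ at $v$.

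This function is symmetric about $\frac12$, so the slope is nonpositive for $v>\frac12$. That gives the lower bound in (6). The case $c=0$ and $J_n\ge0$ give $\ell(1-v)\le P$, which is the upper bound. ∎

## 3. Minimizers do not depend on the auxiliary variable

**Proposition 6.** *For every $v\in(\frac12,1)$ there is $\delta(v)>0$ with the following property. If $n\ge4$ and some minimizer for $J_n(v)$ has $\nu_z\not\equiv0$, then*
$$I_\infty(v)\le J_n(v)-\delta(v).$$
*Consequently, for all large $n$, every minimizer for $J_n(v)$ has the form $E_0\times\mathbb R$.*

*Proof.* All constants in this proof depend only on $v$. By (1) and (6), $P$ and $\ell$ lie between two such positive constants. Put $\beta=\mathbb E\nu_z$. Reflecting $z$ if necessary, assume $\beta\ge0$.

**Step 1: a tail bound.** For $Y=\psi(z)e_z$, the first identity in (5) reads
$$\mathbb E\big[\psi'(z)(1-\nu_z^2)-2z\psi(z)+\ell\psi(z)\nu_z\big]=0.\tag{7}$$
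Take $\psi=z\,e_\eta$, where $e_\eta=\exp\big(\frac34z^2/(1+\eta z^2)\big)$ and $\eta>0$. Since $0\le\psi'\le(1+\frac32z^2)e_\eta$, we get
$$\mathbb E\big[(\tfrac12z^2-\ell|z|-1)\,e_\eta\big]\le0.$$
The bracketed polynomial is at least $1$ outside a fixed interval. Letting $\eta\to0$ gives
$$\mathbb E\,e^{3z^2/4}\le C.\tag{8}$$

**Step 2: the key identity.** Taking $\psi=1$ in (7) and using (5) gives
$$\mathbb Ez=\tfrac12\ell\beta,\qquad\int_Ez\,d\sigma=-\tfrac12P\beta.\tag{9}$$
Now consider the field
$$Y(x,z)=(2zx,\ n-|x|^2).$$
It satisfies $\operatorname{div}_UY=0$, so $\mathbb E[Y\cdot\nu]=0$. The mixed terms in $\nu\cdot DY\,\nu$ cancel, leaving $2z|\nu_x|^2$. Thus (5) gives $\mathbb E[z(1-\nu_z^2)]=0$, that is,
$$\mathbb E[z\nu_z^2]=\tfrac12\ell\beta.\tag{10}$$

Finally take $Y=(1+z^2)e_z$, for which $\operatorname{div}_UY=-2z^3$. Combining the two identities in (5), and then using (10), gives
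$$P\,\mathbb Ez^3+\ell\int_Ez^3\,d\sigma=-P\,\mathbb E[z\nu_z^2]=-\tfrac12P\ell\beta.\tag{11}$$

**Step 3: a uniform lower bound on $\beta$.** We test stability with a translation, as in [2, 13]. Differentiating (2) gives
$$(\mathcal L+|A|^2+1+\nu_z^2)\,\nu_z=2\nu_z.$$
Since $|\nabla\nu_z|\le|A|\in L^2$, the cutoffs (4) justify integration by parts. So $Q(\nu_z)=-2\,\mathbb E\nu_z^2$ and $Q(\nu_z,1)=-2\beta$, where $Q(\cdot,\cdot)$ is the associated bilinear form. Also $Q(1)\le-1$. Therefore
$$0\le Q(\nu_z-\beta)\le-2\,\mathbb E\nu_z^2+3\beta^2.$$
In particular $\beta>0$. By (10), Hölder's inequality, (8) and $|\nu_z|\le1$,
$$\tfrac12\ell\beta\le(\mathbb Ez^4)^{1/4}\big(\mathbb E|\nu_z|^{8/3}\big)^{3/4}\le C(\mathbb E\nu_z^2)^{3/4}\le C'\beta^{3/2}.$$
Hence
$$\beta\ge c>0.\tag{12}$$

**Step 4: the competitor.** Let $N\ge2$, $\varepsilon=(N-1)^{-1/2}$ and $|\tau|\le1$. Define the symmetric set
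$$\widetilde E=\{(x,y)\in\mathbb R^n\times\mathbb R^N:\ (x,\ |y|-\varepsilon^{-1}-\tau)\in E\}.$$

Under Gaussian measure, $t=|y|-\varepsilon^{-1}$ has density $c_\varepsilon\pi^{-1/2}e^{-t^2}R_\varepsilon(t)$, where $c_\varepsilon$ is a normalizing constant and
$$R_\varepsilon(t)=\mathbf 1_{\{\varepsilon t>-1\}}\exp\Big(\frac{\log(1+\varepsilon t)-\varepsilon t}{\varepsilon^2}+\frac{t^2}2\Big)\le e^{t^2/2}.$$
We have
$$\big|R_\varepsilon(t)-1-\tfrac13\varepsilon t^3\big|\le C\varepsilon^2(1+t^6)e^{t^2/2}.$$
For $|\varepsilon t|\le\frac12$ this is Taylor's formula. Otherwise $1\le4\varepsilon^2t^2$, and each of the three terms satisfies the bound separately. Since $t^3$ is odd, it follows that $c_\varepsilon=1+O(\varepsilon^2)$.

The density of $z=t-\tau$, divided by $\pi^{-1/2}e^{-z^2}$, is therefore
$$w(z)=1+\tfrac13\varepsilon z^3-2\tau z+O\big((\varepsilon^2+\tau^2)e^{3z^2/4}\big).$$
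The function $|y|$ has unit gradient, and $\{y=0\}$ has codimension at least two. Polar coordinates thus give $\gamma(\widetilde E)=\int_Ew\,d\sigma$ and $P(\widetilde E)=P\,\mathbb Ew$. By (8), (9) and (11),
$$\gamma(\widetilde E)=v+\tau P\beta+\frac\varepsilon3\int_Ez^3\,d\sigma+O(\varepsilon^2+\tau^2),$$
$$P(\widetilde E)+\ell\,\gamma(\widetilde E)=P+\ell v-\tfrac16P\ell\beta\,\varepsilon+O(\varepsilon^2+\tau^2).$$

By (12) and the intermediate value theorem, for small $\varepsilon$ there is $\tau$ with $|\tau|\le C\varepsilon$ and $\gamma(\widetilde E)=v$. For this $\tau$,
$$I_\infty(v)\le P(\widetilde E)\le J_n(v)-c\varepsilon+C\varepsilon^2.$$
Choosing $N$ large, depending only on $v$, proves the first assertion.

Since $J_n(v)\le I_n(v)\to I_\infty(v)$, that inequality fails for all large $n$. Then $\nu_z\equiv0$, so $D_z\mathbf 1_E=0$ and $E=E_0\times\mathbb R$. ∎

## 4. Convexity

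The next statement is a version of Heilman's convexity theorem [9]; see also Lee [11]. We give a short proof that also rules out singularities.

**Proposition 7.** *Let $v>\frac12$ and $n\geq 4$, and let $E_0\times\mathbb R$ be a minimizer for $J_n(v)$. Then, after a rotation, $E_0=K\times\mathbb R^{n-k}$, where $K$ is bounded, symmetric and convex, with smooth boundary.*

*Proof.* Write $\Sigma=\Sigma_0\times\mathbb R$ and work on $\Sigma_0\subset\mathbb R^n$, where cutoffs as in (4) also exist. With $h=x\cdot\nu$, equation (2) reads $H=h-\ell$. By (6), $\ell>0$.

Let $f$ be an even Lipschitz function with compact support in $\Sigma_0$. Then $f(x)z$ is even and has mean zero. Apply (3) to it, after truncating $z$. Since $\mathbb Ez^2=\frac12$, we obtain
$$\mathbb E|\nabla f|^2\ge\mathbb E(|A|^2-1)f^2.\tag{13}$$
There is no constraint on the mean of $f$.

Simons' identity is $\Delta A=\nabla^2H+HA^2-|A|^2A$. Also $\nabla^2h=\nabla_{x^\top}A+A-hA^2$, where $x^\top$ is the tangential part of $x$. Together they give
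$$\mathcal LA=(1-|A|^2)A-\ell A^2,\qquad\mathcal LH=(1-|A|^2)H-\ell|A|^2.\tag{14}$$

*Mean convexity.* Let $b=\min(H,0)$. Multiply the second equation in (14) by $\zeta_j^2b$, integrate by parts, and apply (13) to $\zeta_jb$. This gives
$$\ell\,\mathbb E\big[\zeta_j^2|A|^2|b|\big]\le\mathbb E\big[b^2|\nabla\zeta_j|^2\big].$$
The right side tends to zero by (4), because $|b|\le|x|+\ell$. Hence $H\ge0$, that is, $x\cdot\nu\ge\ell$.

*Smoothness.* For every $|q|<\ell$ we now have $(x-q)\cdot D\mathbf 1_{E_0}\le0$. So $E_0$ is star-shaped with respect to every point of the ball $\{|q|<\ell\}$. Up to a null set, it is therefore a connected open set with locally Lipschitz boundary. On a Lipschitz graph, $H=h-\ell$ is a uniformly elliptic equation, and it holds weakly by (5). De Giorgi's theorem and Schauder theory show that all of $\partial E_0$ is smooth.

*Convexity.* Let $B=\min(A,0)$, defined spectrally. This is the nearest-point projection of $A$ onto the convex cone of negative semidefinite tensors. It is therefore locally Lipschitz, and almost everywhere
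$$\langle\nabla A,\nabla B\rangle\ge|\nabla B|^2\ge\big|\nabla|B|\big|^2,\qquad\langle B,\nabla A\rangle=\tfrac12\nabla|B|^2.$$
Let $\eta_R$ be a radial cutoff equal to $1$ on $\{|x|\le R\}$, with $|\nabla\eta_R|\le C/R$. Pair the first equation in (14) with $\eta_R^2B$, integrate by parts, and apply (13) to $\eta_R|B|$. We obtain
$$\ell\,\mathbb E\big[\eta_R^2\operatorname{tr}(-B)^3\big]\le\mathbb E\big[|B|^2|\nabla\eta_R|^2\big].$$
The right side tends to zero by Lemma 4(a). So $A\ge0$. The closure of $E_0$ is connected and locally convex, hence convex.

The recession cone of a symmetric convex set is a subspace. Splitting it off leaves a bounded factor $K$. ∎

## 5. A sharp bound on the dimension

Let $K\subset\mathbb R^k$ be as in Proposition 7. From now on $\mathbb E$, $\mathcal L$ and $Q$ refer to $\partial K$. Thus $H=h-\ell$ with $\ell>0$, and
$$Q(f)=\mathbb E\big[|\nabla f|^2-(1+|A|^2)f^2\big]\ge0\quad\text{for even }f\text{ with }\mathbb Ef=0.\tag{15}$$

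**Proposition 8.** *If $k\ge2$, then $\ell^2(k+1)\le4$.*

Equality holds for the ball of radius $\sqrt{k+1}$, which is La Manna's stability threshold [10]. The proof uses vector-valued test functions $u\nu$, an idea of do Carmo, Ritoré and Ros [7] that was also used in [17]. Related test functions appear in [8, 14].

*Proof.* We use the standard identities
$$\mathcal Lx=-x+\ell\nu,\qquad\mathcal L\nu=-|A|^2\nu.\tag{16}$$
Define
$$M=\mathbb E[x\otimes\nu],\qquad N=\mathbb E[\nu\otimes\nu],\qquad W=1-\mathbb E|A|^2.$$
Extend $A$ by zero in the normal direction. Computing $\mathbb E[\nabla x_i\cdot\nabla\nu_j]$ in two ways with (16) gives
$$\mathbb EA=M-\ell N=\mathbb E\big[|A|^2\,x\otimes\nu\big].\tag{17}$$
Since $K$ is bounded, $N$ is positive definite. By convexity, $M$ is symmetric and $M\ge\ell N$.

Choose an orthonormal basis with $Ne_i=n_ie_i$. Then $0<n_i<1$ and $\sum n_i=1$. Put
$$g_i=\ell\,(M^{-1})_{ii}>0,\qquad\theta=\sum_i\frac{n_i^2}{1+2n_i}.$$
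Cauchy–Schwarz and $n_i/(1+2n_i)<\frac13$ give
$$\frac1{k+2}\le\theta<\frac13.\tag{18}$$

For vector-valued functions, let $Q$ denote the sum over components. Write $x_b=x\cdot b$. Direct computation and (16) give
$$Q(u\nu)=q(u):=\mathbb E\big[|\nabla u|^2-u^2\big],\qquad q(u,x_b)=-\ell\,\mathbb E[u\,\nu\cdot b].\tag{19}$$

*First test function.* The function $x_b\nu-Mb$ is even and has mean zero. By (15), (17) and (19),
$$0\le Q(x_b\nu-Mb)=-\ell\,Mb\cdot b+(2+W)|Mb|^2-2\ell\,Nb\cdot Mb.$$
Taking $b=M^{-1}e_i$ gives
$$g_i(1+2n_i)\le2+W.\tag{20}$$

*Second test function.* For $b=n_iM^{-1}e_i$, the function $(\nu_i-x_b)\nu$ is even and has mean zero. By (15), (16) and (19),
$$0\le q(\nu_i-x_b)=\mathbb E\big[(|A|^2-1)\nu_i^2\big]+n_i^2g_i.$$
Summing over $i$ and using (20) gives $W\le(2+W)\theta$. Equivalently, $2+W\le2/(1-\theta)$. Since $M_{ii}(M^{-1})_{ii}\ge1$, inequality (20) now yields
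$$M_{ii}\ge\ell\mu_i,\qquad\mu_i:=\tfrac12(1-\theta)(1+2n_i).\tag{21}$$
By (18), $\mu_i\ge(1+2n_i)/3\ge n_i$.

*Conclusion.* Taking $u=x_i$ and $b=e_i$ in (19) gives $\mathbb Ex_i^2=1-n_i+\ell M_{ii}$. So the Cauchy–Schwarz inequality $M_{ii}^2\le n_i\,\mathbb Ex_i^2$ becomes
$$M_{ii}(M_{ii}-\ell n_i)\le n_i(1-n_i).$$
With (21), this gives $\ell^2\mu_i(\mu_i-n_i)\le n_i(1-n_i)$. Divide by $1+2n_i$ and sum over $i$:
$$\frac{\ell^2}4(1-\theta)\big(k-(k+2)\theta\big)\le1-3\theta.$$
Finally, by (18),
$$(1-\theta)\big(k-(k+2)\theta\big)-(k+1)(1-3\theta)=(1+\theta)\big((k+2)\theta-1\big)\ge0.$$
Since $1-3\theta>0$, it follows that $\ell^2(k+1)\le4$. ∎

**Proof of Theorem 1.** Fix $v>\frac12$, write $d=d(v)$, and take $n'\ge d$ large. By Propositions 6 and 7, every minimizer for $J_{n'}(v)$ has the form $K\times\mathbb R^{n'-k}\times\mathbb R$.

If $k\ge2$, Proposition 8 and (6) give $k+1\le\frac4\pi(v-\frac12)^{-2}$, so $k<d$. This also holds if $k=1$, because $d\ge5$. Hence
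$$J_{n'}(v)=P(K)\ge I_d(v)\ge I_{n'}(v)\ge J_{n'}(v).$$
Therefore
$$I_d(v)=I_\infty(v)=J_{n'}(v)\quad\text{for all large }n'.\tag{22}$$

Now let $E\subset\mathbb R^n$ attain $I_\infty(v)$. For large $n'$, the set $E\times\mathbb R^{n'-n}\times\mathbb R$ is a minimizer for $J_{n'}(v)$. It therefore has the form above, and so does $E$. ∎

## 6. A volume bound for convex critical sets

Define
$$m(s)=\int_0^\infty e^{-st-t^2}\,dt=\sqrt\pi\,e^{s^2/4}\,\Phi(-s/\sqrt2).$$
This function is decreasing and satisfies $2m'=sm-1$.

**Proposition 9.** *Let $K\subset\mathbb R^k$ be bounded, symmetric and convex, with smooth boundary and $\gamma(K)\ge\frac12$. Suppose that $H=h-\ell$ on $\partial K$, with $0\le\ell\le1$. Then*
$$0.95\,\gamma(K)\le m(-\ell)\,P(K).$$

We need three elementary inequalities.

**Lemma 10.** *For $w\ge0$ and $0\le u\le2$,*
$$m(w)\ge\frac w{w^2+2},\qquad w\,m(w-1)\le\frac87,\qquad8\,\frac{\sinh u}u-e^u\ge6.65.$$

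*Proof.* The first follows from $0<4m''(w)=(w^2+2)m(w)-w$.

The function $w\,m(w-1)$ vanishes at $0$ and tends to $1$ at infinity. By the differential equation for $m$, its value at any critical point is $w^2/(w^2-w+2)$. This is at most $\frac87$, because $8(w^2-w+2)-7w^2=(w-4)^2$.

For the third, the Taylor series of the left side is
$$c(u)+\frac{u^4}{40}-\frac{u^5}{120}+\frac{u^6}{5040}+\cdots,\qquad c(u)=7-u+\tfrac56u^2-\tfrac16u^3.$$
The coefficient of $u^j$ is at least $-1/j!$, and $\sum_{j\ge7}2^{j-5}/j!<0.0011$. So on $[0,2]$ the sum is at least $c(u)+u^4(\frac1{40}-\frac u{100})$.

On $[1,2]$, $c$ is increasing and $c(1)=\frac{20}3>6.65$. On $[0,1]$, the sum is at least the convex function $c(u)+0.015u^4$. At $u=\frac34$, this function exceeds $6.653$ and its derivative lies in $(-0.006,0)$. Its tangent line there exceeds $6.65$ on $[0,1]$. ∎

**Proof of Proposition 9.** The argument is a weighted version of the dilation computation of Colding and Minicozzi [6].

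For each boundary point, $K$ lies in a slab of half-width $h$. Since $\gamma(K)\ge\frac12$, this gives $h\ge\Phi^{-1}(\frac34)>\frac23$.

For a function $F(\rho,h)$ and $0<\rho\le1$, put
$$T_F(\rho)=(2\pi)^{-k/2}\rho^{k-1}\int_{\partial K}F(\rho,h)\,e^{-\rho^2|x|^2/2}\,d\mathcal H^{k-1}.$$
In particular, $\frac d{d\rho}\gamma(\rho K)=T_h(\rho)$.

Let $V=x^\top$. Then $\operatorname{div}V=k-1-hH$, $\nabla h=AV$ and $|x|^2=|V|^2+h^2$. Differentiate $T_F$, and use that the tangential divergence of $Fe^{-\rho^2|x|^2/2}V$ has integral zero. This gives
$$T_F'=T_{\mathcal DF}-\frac1\rho\,T_{F_h\,A(V,V)},\qquad\mathcal DF:=F_\rho+h\Big(\frac{h-\ell}\rho-\rho h\Big)F,$$
where $T$ is defined in the same way for any integrand. Since $A\ge0$, we have $T_F'\ge T_{\mathcal DF}$ whenever $F$ is nonincreasing in $h$.

Write $u=\log(1/\rho)$ and choose
$$F(\rho,h)=\begin{cases}\dfrac{4\rho}{3h},&0<\rho<e^{-2},\\[2mm] m(2hu-\ell),&e^{-2}\le\rho\le1.\end{cases}$$
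Both pieces are nonincreasing in $h$.

On the first piece, $1/h+h/4\ge1\ge\ell$, so
$$\mathcal DF=\tfrac43\big(h^{-1}+h-\ell-\rho^2h\big)\ge\big(1-\tfrac43e^{-4}\big)h\ge0.95\,h.$$

On the second piece, put $w=2hu$. The equation for $m$, the bound $m(w-\ell)\le m(w-1)$, and Lemma 10 give
$$\frac{\mathcal DF}h=e^u-w\,m(w-\ell)\Big(e^u-\frac{\sinh u}u\Big)\ge\frac17\Big(8\,\frac{\sinh u}u-e^u\Big)\ge0.95.$$

At $\rho=e^{-2}$ the function $F$ jumps upward. Indeed, since $h>\frac23$,
$$m(4h-\ell)\ge m(4h)\ge\frac{4h}{16h^2+2}\ge\frac8{41h}>\frac{4e^{-2}}{3h}.$$

Finally, $T_F(0+)=0$ and $T_F(1)=m(-\ell)P(K)$. Therefore
$$m(-\ell)P(K)\ge0.95\int_0^1T_h\,d\rho=0.95\,\gamma(K).\qquad∎$$

## 7. Proofs of Theorems 2 and 3

Let $S(v)$ and $C(v)$ be the perimeters of the centered interval and the centered disk of measure $v$. If the interval has half-width $t$ and the disk has radius $r$, then
$$S=2\varphi(t),\quad S'=-t,\quad SS''=-1;\qquad C=re^{-r^2/2},\quad CC''=-1-r^{-2}.$$
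We use the values
$$S(\tfrac34)=0.41170\ldots,\quad C(\tfrac34)=0.41627\ldots,\quad G(\tfrac34)=0.44940\ldots,\quad m(-1)=1.73023\ldots.$$

**Proof of Theorem 2.** Let $v\ge\frac34$. By Theorem 1, $I_\infty(v)$ is attained, and every set attaining it is a cylinder over a convex body $K\subset\mathbb R^k$ as in Section 5. We show that $k=1$.

Suppose $k\ge3$. Proposition 8 gives $\ell\le1$, so Proposition 9 gives
$$P(K)\ge\frac{0.95\cdot0.75}{m(-1)}>0.41179>S(\tfrac34)\ge S(v).$$
This contradicts minimality.

Suppose $k=2$. Then $K$ is a planar minimizer. Milman's theorem [14] states that every minimizer among symmetric sets in $\mathbb R^2$ is a centered disk, a symmetric strip, or the complement of one of these. As $K$ is bounded, it is a disk, and so $C(v)\le S(v)$.

The function $C-S$ is positive at $\frac34$ and tends to $0$ at $1$. It would therefore have a nonpositive minimum inside $(\frac34,1)$. At that point
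$$C''<-1/C\le-1/S=S'',$$
which is impossible at a minimum.

Hence $k=1$, so $I_\infty(v)=S(v)$ and only slabs attain this value. Slabs exist in every dimension. Thus $I_n(v)=I_\infty(v)$ for all $n\ge1$, and the minimizers are exactly the slabs. Taking complements gives the case $v\le\frac14$. ∎

**Proof of Theorem 3.** The upper bound comes from balls of growing dimension. By symmetry, it suffices to prove the lower bound on $[\frac12,\frac34]$.

By (22) and Lemma 5, $I_\infty$ is concave on $(\frac12,1)$. Wherever it is differentiable, $I_\infty'=-\ell$, where $\ell$ is the multiplier of a minimizing body $K$. Write $a=\sqrt2\,\Phi^{-1}(v)$. Then
$$G'(v)=-a,\qquad m(-a)=v/G(v),$$
and $a<1$ for $v\le\frac34$.

Put $\Delta=G-I_\infty$. Suppose that $\Delta(v)\ge0.03$ at a point of differentiability $v\in(\frac12,\frac34)$. Since $G\le\pi^{-1/2}$, we have $I_\infty(v)\le0.95\,G(v)$. If $\ell\le1$, Proposition 9 gives $m(-\ell)\ge v/G(v)=m(-a)$, so $\ell\ge a$. If $\ell>1$, then $\ell\ge a$ as well. In both cases $\Delta'(v)=\ell-a\ge0$.

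So once the locally Lipschitz function $\Delta$ exceeds $0.03$, it is nondecreasing up to $v=\frac34$. By Theorem 2,
$$\Delta(\tfrac34)=G(\tfrac34)-S(\tfrac34)<0.038.$$
Hence $\Delta\le0.038$ on $(\frac12,\frac34]$.

Finally, symmetry and concavity give $I_n(\frac12)\ge J_n(\frac12)\ge J_n(v)$ for every $v$. Let $n\to\infty$ using (22), and then let $v\downarrow\frac12$. ∎
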